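# Tough graphs have nearly spanning cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large constant $t$, every $t$-tough graph on $n\ge3$ vertices has a cycle of length at least $(1-t^{-1/6000})n$. The previous bound for constant toughness was $\Omega(n^{9/131})$. We also construct $3/2$-tough graphs of circumference $O(\log^2 n)$, disproving a conjecture of Segal and Verstraete.

## 1. Introduction

Let $\omega(G)$ be the number of components of $G$, and let $\operatorname{circ}(G)$ be the length of a longest cycle. A graph is *$t$-tough* if $|S|\ge t\,\omega(G-S)$ whenever $\omega(G-S)\ge2$. Chvátal [6] conjectured that some constant toughness forces a Hamilton cycle. The conjecture is open, and the constant would have to be at least $9/4$ [3].

The best previous bounds for general tough graphs are the following.

* Every 2-connected $t$-tough graph has circumference $\Omega_t(\log n)$, by Segal and Verstraete [15] and Shan [17].
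* Segal and Verstraete [16] proved a polynomial bound for every $t>14$. Their exponent is $9/176$ for $t=15$ and $9/131$ for $t\ge266/5$. They suggested that the exponent might tend to $1$ as $t\to\infty$, and conjectured a polynomial bound for every $t>1$.
* Christoph, Hunter and Sudakov [5] found a cycle of length $(1-o(1))n$ when $t/\log^3n\to\infty$.

Ma and Zhao [12] obtained linear cycles under a different hypothesis, in which each component $X$ of $G-S$ other than the largest is counted with weight $|X|^{1/8}$. Toughness does not imply that hypothesis.

Our main result is an approximate form of Chvátal's conjecture for constant toughness.

**Theorem 1.** *There is an absolute constant $t_0$ such that, for all $t\ge t_0$, every $t$-tough graph $G$ on $n\ge3$ vertices satisfies*
$$\operatorname{circ}(G)\ge(1-t^{-1/6000})\,n .$$

Thus constant toughness forces linear circumference, and the conclusion of [5] holds whenever $t\to\infty$, however slowly. We do not obtain Hamiltonicity, and our $t_0$ is very large. For smaller $t$ we add two short results.

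**Proposition 2.** *For every $t>14$, every $t$-tough graph on $n$ vertices has circumference $\Omega_t(n^{9/95})$.*

**Proposition 3.** *There are arbitrarily large $3/2$-tough graphs of circumference $O(\log^2n)$.*

Proposition 2 improves the exponent of [16] throughout its range, by a change to one step of that paper. Proposition 3 disproves the conjecture of [16] for $1<t\le3/2$.

**Outline.** We delete few vertices so that the remaining components are sublinear expanders, in the spirit of Komlós and Szemerédi [10]. Inside an expander, prescribed pairs can be joined by disjoint paths of large total length (Section 4). Using toughness (Section 3), we then build in a single step a cycle that is well connected to every expander (Section 5). This avoids the constant-factor loss in each merging round of [16]. Finally, a cycle of maximum weight, for suitable weights, must be nearly spanning, since otherwise more expanders can be inserted into it (Sections 6 and 7).

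Section 3 uses iterated rounding and relaxation, due to Jain [9] and Lau, Naor, Salavatipour and Singh [11]. Obtaining an Euler tour from two spanning trees is Jaeger's idea [8]. Shan [18] used it to join expanders in dense almost regular tough graphs.

## 2. Tools

We identify vertex sets with the subgraphs they induce. "Disjoint" means vertex-disjoint. We write $N(U)$ for the set of neighbours of $U$ outside $U$, and $\delta(U)$ for the set of edges leaving $U$. A *balanced separator* of a graph $H$ is a vertex set whose deletion leaves components of order at most $2|H|/3$.

Let $R\subseteq V(H)$ be a set of *terminals*. A set $U$ *separates* $R$ if $\emptyset\ne U\cap R\ne R$. A *connector* is a tree with vertex set $R$ together with, for each tree edge $rr'$, an $r$–$r'$ path in $H$ with no internal terminal. Any family of paths between terminals whose pairs of ends form a connected graph on $R$ yields a connector: cut the paths at terminals and discard surplus pieces.

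Besides Menger's theorem, we use the following results.

**(T1)** [13, 19] Every $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees.

**(T2)** (West and Wu [20]) If $|\delta(U)|\ge10k$ for every $U$ separating $R$, then there are $k$ connectors all of whose paths are pairwise edge-disjoint.

**(T3)** (Jain's uncrossing lemma [9]) Let $E,F$ be edge sets on $V$, let $R\subseteq V$, and let $p$ be a positive integer. Put $f(U)=p\cdot\mathbf 1[U\text{ separates }R]-|\delta_F(U)|$. Suppose $z\in(0,1)^E$ satisfies $z(\delta_E(U))\ge f(U)$ for all $U$, and call $U$ *tight* if equality holds. Then the span of the incidence vectors of the cuts $\delta_E(U)$ with $U$ tight has a basis given by a laminar family of tight sets.

**(T4)** (Alon, Seymour and Thomas [2]) A graph $H$ with no $K_r$ minor has a balanced separator of size at most $r^{3/2}|H|^{1/2}$.

**(T5)** (Birmelé [4]) A graph with no cycle longer than $\ell$, where $\ell\ge2$, has treewidth less than $\ell$. Hence it has a balanced separator of size at most $\ell$.

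**(T6)** (Robertson and Seymour [14, (5.3)]) Let $T\subseteq V(H)$, and let $H$ contain a $K_r$ minor with $r\ge3|T|/2$. Suppose there is no set $S$ with $|S|<|T|$ such that some branch set lies in a component of $H-S$ avoiding $T$. Then for every partition $T_1,\dots,T_m$ of $T$ there are disjoint connected subgraphs $H_1,\dots,H_m$ with $V(H_i)\cap T=T_i$.

**(T7)** (Aharoni and Berger [1]) Let $J$ be a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, on the ground set of a matroid with $2\Delta$ disjoint bases. Then some base is an independent set of $J$.

**(T8)** If $\mathcal T$ is a spanning tree of a multigraph and $A_0$ is a set of edges outside $\mathcal T$, then some $A_1\subseteq E(\mathcal T)$ makes all degrees of $A_0\cup A_1$ even. (Take the sum of the fundamental cycles of the edges in $A_0$.)

## 3. Internally disjoint connectors

**Lemma 4.** *Let $k\ge1$ be an integer and let $R$ be an independent set in a graph $H$, with $|R|\ge2$. Suppose that for every $S\subseteq V(H)\setminus R$, at most $1+|S|/(320k)$ components of $H-S$ meet $R$. Then there are $k$ connectors all of whose paths are pairwise internally disjoint.*

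*Proof.* Taking $S=\emptyset$ shows that $R$ lies in one component, so we may assume that $H$ is connected. Put $p=10k$. It suffices to find an edge set $F$ in which every nonterminal has degree at most three and $|\delta_F(U)|\ge p$ for every $U$ separating $R$. Indeed, (T2) then applies to $F$, and two edge-disjoint paths cannot both pass through a vertex of degree at most three.

*Step 1: a fractional solution.* Give the nonterminals arbitrary lengths $\ell_v\ge0$, and give terminals length zero. The length of a path is the sum of the lengths of its vertices. Let $b_v$ be the least length of a path from $R$ to $v$. For $\rho\ge0$ put
$$S_\rho=\{v: b_v-\ell_v\le\rho<b_v\}.$$
This set contains no terminal, and $\int_0^\infty|S_\rho|\,d\rho=\sum_v\ell_v$.

Let $c(\rho)$ be the number of components of the graph on $R$ joining terminals at distance at most $\rho$. By induction along the path, every vertex $v$ of a path in $H-S_\rho$ starting in $R$ has $b_v\le\rho$. So the terminals nearest to two consecutive vertices of such a path are at distance at most $2\rho$. Hence $c(2\rho)\le1+|S_\rho|/(32p)$.

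By Kruskal's algorithm, a minimum spanning tree of $R$ under these distances has length
$$\int_0^\infty(c(\rho)-1)\,d\rho\le\frac1{16p}\sum_v\ell_v.$$
So for every choice of $\ell$, some connector has at most this total length. By the minimax theorem there is a random connector in which each nonterminal lies on at most $1/(16p)$ paths in expectation.

Let $z_e$ be $p$ times the expected number of its paths using $e$. Then $z(\delta(U))\ge p$ whenever $U$ separates $R$, and $z(\delta(v))\le1/8$ for each nonterminal $v$. Since $R$ is independent, $z_e\le1/8$ for every $e$.

*Step 2: rounding.* We maintain disjoint edge sets $F$ and $E$, starting with $F=\emptyset$ and $E=E(H)$. Let $B$ be the set of nonterminals of degree at least four in $F\cup E$. We keep two invariants: no edge of $F$ meets $B$, and the following system has a solution $z\in[0,1]^E$:
$$z(\delta_E(U))\ge p-|\delta_F(U)|\quad(U\text{ separates }R),\qquad z(\delta_E(v))\le\tfrac18\quad(v\in B).$$

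While $E\ne\emptyset$, take an extreme solution $z$. If some $z_e=0$, delete $e$ from $E$. Otherwise, if some $z_e>1/8$, then $e$ has no end in $B$, and we move $e$ from $E$ to $F$. Both operations preserve the invariants, since $B$ can only shrink. When $E=\emptyset$ we have $B=\emptyset$, and $F$ is as required.

It remains to rule out that $E\neq\emptyset$ and $0<z_e\le1/8$ for all $e\in E$. Suppose this happens, and let $\mathcal L$ be the laminar family from (T3). Since $z$ is extreme,
$$|E|\le|\mathcal L|+|B|.\tag{1}$$
As $2|E|\ge4|B|$, the family $\mathcal L$ is nonempty. For each $U\in\mathcal L$, the value $z(\delta_E(U))$ is a positive integer.

Give each vertex $v$ exactly $\deg_E(v)$ tokens. Each vertex of $B$ keeps two. All other tokens pass to the smallest member of $\mathcal L$ containing the vertex, if there is one. A vertex of $B$ passes on at least two tokens, and at least half of its tokens. Regard $\mathcal L$ as a forest under inclusion.

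* A leaf $U$ has $|\delta_E(U)|\ge8$, so it receives at least four tokens.
* Suppose $U$ has exactly one child $U'$. Their cuts are distinct and have integer $z$-values, so they differ in at least two edges. Each such edge has an end in $U\setminus U'$. So $U$ receives at least two tokens.

There are more leaves than members with two or more children. Therefore $2|E|>2|\mathcal L|+2|B|$, contradicting (1). ∎

## 4. Expanders

In Sections 4–7, $t$ is sufficiently large and
$$\sigma=2048,\qquad \kappa=\sigma+3,\qquad \varepsilon=t^{-1/5001},\qquad x_0=\varepsilon^{-5000}=\varepsilon t.$$
Thus every $x\ge x_0$ is large and satisfies $\varepsilon\ge x^{-1/5000}$.

An *expander* is a graph $W$ on $x\ge x_0$ vertices such that

* **(E1)** $\omega(W-S)\le1+|S|/\sigma$ for every $S\subseteq W$;
* **(E2)** $|N_W(U)|\ge x^{-0.02}|U|$ for every $U\subseteq W$ with $|U|\le x/2$.

Put $g(y)=\varepsilon y^{0.99}$. Define $h(\emptyset)=0$, and $h(X)=3\sigma+g(|X|)$ for a nonempty set $X$. Then $h$ is subadditive and $h(X)\le4\sigma|X|$. For $\theta\in\{1/2,1\}$, call $Z\subseteq V(H)$ *$\theta$-optimal* in $H$ if it maximises
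$$\theta\sum_{X\text{ a component of }H-Z}h(X)-|Z|.$$

**Lemma 5.** *Let $Z$ be $\theta$-optimal in $H$.*

(a) $|Z|\le3\sigma\,\omega(H-Z)+\varepsilon|H|$.

(b) *If a component $W$ of $H-Z$ is partitioned into $S,X_1,\dots,X_m$, with no edges between distinct $X_i$, then $\sum_i h(X_i)\le h(W)+|S|/\theta$.*

(c) *Every component of $H-Z$ with at least $x_0$ vertices is an expander.*

*Proof.* The maximum is nonnegative, which gives (a). For (b), compare $Z$ with $Z\cup S$ and use subadditivity.

For (c), let $W$ be a component of order $x\ge x_0$. Apply (b) to the components $X_1,\dots,X_m$ of $W-S$. Since $g(x)\le\sum_i g(|X_i|)+|S|$, we obtain $3\sigma(m-1)\le3|S|$. This is (E1).

Now let $1\le u=|U|\le x/2$ and $s=|N_W(U)|$. Applying (b) with $S=N_W(U)$ gives
$$2s\ge g(u)+g(x-u-s)-g(x)\ge g(u)+g(x-u)-g(x)-s.$$
By concavity, $g(x)-g(x-u)\le ug'(u)=0.99\,g(u)$. Hence $s\ge g(u)/300\ge x^{-0.02}u$. ∎

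**Lemma 6.** *Let $W$ be an expander of order $x$, and let $|Y|\le x^{0.98}/24$. Then $W-Y$ contains a $K_{\lceil x^{1/4}\rceil}$ minor and a cycle of length at least $2x^{0.97}$.*

*Proof.* Let $S$ be a balanced separator of $W-Y$. If $|Y\cup S|\le x/4$, then some union of components of $W-Y-S$ has size between $x/12$ and $x/2$. To see this, take all components but the largest if the largest exceeds $x/2$. Otherwise add components in decreasing order of size until reaching $x/4$.

By (E2), we therefore have $|Y\cup S|\ge x^{0.98}/12$ in all cases. So $|S|\ge x^{0.98}/24$. Now apply (T4) and (T5). ∎

**Lemma 7 (routing).** *Let $W$ be an expander of order $x$, and let $B\subseteq W$ with $|B|\le x^{0.2}$. There are disjoint sets $K,T\subseteq W$, with $K\cap B=\emptyset$ and $N_W(K)\subseteq T$, that have the following property. Every nonempty set $M$ of disjoint pairs from $T$ can be joined by disjoint paths whose interiors lie in $K$ and together contain at least $x^{0.97}$ vertices.*

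*If $|B|\le\sigma$, we may take $T=B$.*

*Proof.* Consider pairs $(K,T)$ of disjoint sets with $K\cap B=\emptyset$, $N_W(K)\subseteq T$ and $|K|\ge x/2$. One such pair is $(W\setminus B,B)$. Choose one with $|T|$ minimum. If $|T|<|B|$, then $T$ separates a vertex of $B$ from $K$, so $|T|\ge\sigma$ by (E1). Thus when $|B|\le\sigma$ we may choose $(W\setminus B,B)$.

By (E2), $|W\setminus(K\cup T)|\le x^{0.22}$. Let $H=W[K\cup T]$. We first observe:

(∗) *If $|S|<|T|$, the union $Y$ of the components of $H-S$ avoiding $T$ has at most $x^{0.22}$ vertices.*

Indeed, $Y\subseteq K$ and $N_W(Y)\subseteq S$. Minimality of $|T|$ gives $|Y|<x/2$, and (E2) applies.

By Lemma 6, $H$ has a $K_{\lceil x^{1/4}\rceil}$ minor. If a set $Y$ as in (∗) contained a branch set, it would contain every branch set avoiding $S$. There are more than $x^{0.22}$ of these, which is impossible. So (T6) applies to the partition of $T$ into the pairs of $M$ and singletons. It gives disjoint paths joining the pairs of $M$, with interiors in $K$. Let $L$ be their union.

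If $|L\cap K|\ge x^{0.97}$, we are done. Otherwise Lemma 6 gives a cycle $C$ in $K\setminus L$ of length at least $2x^{0.97}$. By (∗) and Menger's theorem, $H$ has $|T|$ disjoint paths from $T$ to $C$. Each meets $T$ only in its first vertex and $C$ only in its last.

Take the $2|M|$ paths starting at the vertices paired by $M$, and shorten each to start at its last vertex in $L$. Two of them now start on the same path of $L$. Reroute that path through these two paths and the longer arc of $C$ between their ends. ∎

## 5. A cycle well connected to every expander

**Lemma 8.** *Let $G$ be $t$-tough, and let $\mathcal W$ be a nonempty family of disjoint induced expanders in $G$. Put $a_W=\lceil|W|^{0.2}/2\rceil$. There are a cycle $D_0$ and, for each $W\in\mathcal W$, a list $\mathcal Q_W$ of $a_W$ paths that start in $W$ and end on $D_0$, such that each vertex lies on at most $\kappa$ paths of all the lists together. Single-vertex paths are allowed.*

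*Proof. Step 1: a sparse system of links.* For each $W$, add to $G$ a terminal adjacent to all of $W$. After deleting $S\subseteq V(G)$, at most $|S|/x_0$ terminals are isolated, and there are at most $1+|S|/t$ other components. So Lemma 4 applies with $k=\sigma$.

Remove the terminals from the resulting paths, and cut the paths at all vertices of $\bigcup\mathcal W$. For each connector, the pieces joining distinct members of $\mathcal W$ form a connected multigraph on $\mathcal W$. Keep a spanning tree of it.

We obtain trees $\mathcal T_1,\dots,\mathcal T_\sigma$ on $\mathcal W$. Their edges are paths of $G$, which we call *links*. Links have no internal vertex in $\bigcup\mathcal W$, and each vertex lies on at most two links.

Call $W$ *light* if at most $|W|^{0.2}$ links end in it, and *heavy* otherwise. On average fewer than $2\sigma$ links end in a member of $\mathcal W$, so some member is light.

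*Step 2: a cycle $D_0$ with at least $|W|^{0.97}$ vertices in each light $W$.* If only one member is light, use Lemma 6. Otherwise apply Lemma 7 to each light $W$, with $B$ the set of ends of links in $W$, to obtain $K_W$ and $T_W$.

Form a graph $H$ from the union of all the expanders and all the links by identifying each $K_W$ to a single terminal. The neighbours of this terminal lie in $T_W$, so the terminals are independent.

Let $S$ be a set of nonterminals of $H$. At most $2|S|/\sigma$ links of some $\mathcal T_i$ meet $S$. Consider the multigraph whose vertices are the components of all the graphs $W-S$, for $W\in\mathcal W$, and whose edges are the links of $\mathcal T_i$ avoiding $S$. It is a forest. By (E1) it has at most $|\mathcal W|+|S|/\sigma$ vertices, and it has at least $|\mathcal W|-1-2|S|/\sigma$ edges. So the number of components of $H-S$ containing terminals is at most
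$$1+3|S|/\sigma\le1+|S|/640.$$

Apply Lemma 4 with $k=2$, and then (T8). We obtain internally disjoint paths of $H$ forming a connected spanning multigraph on the terminals, with all degrees even. Each passage of an Euler tour through the terminal $K_W$ specifies a pair of vertices in $T_W$, and these pairs are disjoint. Replacing the passages by the paths from Lemma 7 gives $D_0$.

*Step 3: the lists.* For light $W$, let $\mathcal Q_W$ consist of $a_W$ distinct vertices of $D_0\cap W$.

Orient each $\mathcal T_i$ away from a root, so that at most $\sigma$ links enter each member of $\mathcal W$. At a heavy $W$, the outgoing links outnumber the incoming ones by at least $|W|^{0.2}-2\sigma\ge a_W$. Assign distinct outgoing links as successors of the incoming links, and choose $a_W$ further outgoing links as starting links.

From each starting link, follow successors until a light member is entered. The successor map is injective and no starting link is a successor. So these sequences terminate, and no link is used twice.

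Turn each sequence into a walk in $G$ by joining consecutive links inside their common expander, and continuing inside the final light expander to $D_0$. This is possible because expanders are connected. Shorten each walk to a path with the same ends. This defines $\mathcal Q_W$ for heavy $W$.

A vertex lies on at most two links and at most one single-vertex path, and each expander is entered at most $\sigma$ times. This gives the bound $\kappa=\sigma+3$. ∎

## 6. Inserting expanders into a cycle

**Lemma 9.** *Let $D$ be a cycle with positive vertex weights $w$, and let $\mathcal F$ be a nonempty family of disjoint expanders in $G-V(D)$, each of order at least $x$. Suppose there are $N$ disjoint paths from $\bigcup\mathcal F$ to $D$, with no internal vertex in either set. Suppose that each member of $\mathcal F$ contains between $d$ and $2d$ of their ends, where $d\ge\sigma$ is an integer.*

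*Then for some $j\ge1$ there is a cycle that contains at least $jx^{0.97}$ vertices outside $D$ and omits vertices of $D$ of total weight at most $24j\,w(D)/N$.*

*Proof.* Call the ends of the paths on $D$ *ports*. Pairing consecutive ports gives $\lfloor N/2\rfloor$ disjoint arcs of $D$. At least $N/4$ of them have weight at most $8w(D)/N$. View each of these arcs as an edge joining the members of $\mathcal F$ to which its two ports lead. This defines a multigraph on $\mathcal F$ with at least $d|\mathcal F|/4$ edges and maximum degree at most $2d$.

If it has a loop, replace that arc by a detour through the corresponding expander, using Lemma 7. This proves the lemma with $j=1$.

Otherwise, properly colour the edges greedily with $4d$ colours and keep the $\sigma$ largest colour classes. At least $\sigma|\mathcal F|/16=128|\mathcal F|$ edges remain, and the maximum degree is at most $\sigma$. Choose a vertex-minimal nonempty subgraph $\Gamma$ with
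$$e(\Gamma)>128(|\Gamma|-1).$$
Put $j=|\Gamma|$. Then $j\ge2$, and minimality implies that $\Gamma$ is 128-edge-connected.

Orient $D$, and index the edges of $\Gamma$ by $\mathbb Z_m$ in the cyclic order of their arcs. Let arc $i$ run from port $u_i$ to port $v_i$, and let these ports lead to $X_i$ and $Y_i$ respectively.

Define a second multigraph $\Sigma$ on $V(\Gamma)$. For each $i$ and each $i'\in\{i+1,i+2\}$, it has an edge $(i,i')$ joining $Y_i$ to $X_{i'}$. The ends of edge $i$ of $\Gamma$ are joined in $\Sigma$ by the walk
$$X_i,\ Y_{i-1},\ X_{i+1},\ Y_i,$$
which uses the edges $(i-1,i)$, $(i-1,i+1)$ and $(i,i+1)$. Each edge of $\Sigma$ lies on at most two such walks, so $\Sigma$ is 64-edge-connected. By (T1), the direct sum of the cycle matroids of $\Gamma$ and $\Sigma$ has 32 disjoint bases.

Give edge $i$ of $\Gamma$ the *window* $\{i\}$, and give edge $(i,i')$ of $\Sigma$ the window $\{i,\dots,i'\}$. Each index lies in six windows, so each window meets at most 15 others. By (T7), there are spanning trees $\mathcal T_\Gamma$ of $\Gamma$ and $\mathcal T_\Sigma$ of $\Sigma$ all of whose windows are pairwise disjoint.

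Let $A_0$ consist of the indices $i$ and $i'$ for all edges $(i,i')$ of $\mathcal T_\Sigma$. By (T8), we can add edges of $\mathcal T_\Gamma$ to $A_0$ to obtain a set $A$ with all degrees even in $\Gamma$. Then $|A|\le3j$. Since the windows are disjoint, $i$ and $i'$ are cyclically consecutive in $A$ for every edge $(i,i')$ of $\mathcal T_\Sigma$.

For each $i\in A$, with successor $i'$ in $A$, take the following path. It runs from $Y_i$ along the given path to $v_i$, then along $D$ to $u_{i'}$, and then along the given path to $X_{i'}$. These paths are disjoint, and they cover $D$ except for the interiors of the arcs in $A$. They form a multigraph on $V(\Gamma)$ that contains $\mathcal T_\Sigma$ and has the same degrees as $A$. So this multigraph is connected, and its degrees are even and at most $\sigma$.

An Euler tour pairs up the path ends inside each of the $j$ expanders. Joining these pairs by the case $T=B$ of Lemma 7 gives the required cycle. ∎

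## 7. Proof of Theorem 1

We may assume that $G$ is not complete. Then $n>t$, and every induced subgraph of $G$ has at most $n/t$ components.

**The first decomposition.** Choose a 1-optimal set $Z$ in $G$. Let $\mathcal W$ consist of the components of $G-Z$ of order at least $x_0$. By Lemma 5 these are expanders, and $|Z|\le2\varepsilon n$. The other components contain at most $x_0n/t=\varepsilon n$ vertices. So $\mathcal W$ covers all but $3\varepsilon n$ vertices.

**The cycle.** Take $D_0$ and the lists $\mathcal Q_W$ from Lemma 8. Let each path of $\mathcal Q_W$ place weight $|W|/(\varepsilon a_W)$ on its end in $D_0$, and let $\mu(v)$ be the total weight placed on $v$. Put $w(v)=1+\mu(v)$, so that $w(G)\le2n/\varepsilon$.

Let $D$ be a cycle of maximum $w$-weight. We show that $D$ misses at most $9\varepsilon n$ vertices.

Since $w(D)\ge w(D_0)\ge\mu(G)$, the $\mu$-weight outside $D$ is at most $n$. Call $W\in\mathcal W$ *good* if at least half the paths of $\mathcal Q_W$ end on $D$. Every other $W$ contributes at least $|W|/(2\varepsilon)$ to the $\mu$-weight outside $D$. So the members that are not good contain at most $2\varepsilon n$ vertices.

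**The second decomposition.** For each good $W$, choose a $\frac12$-optimal set $Z_W$ in $W-V(D)$. Call the components of $W-V(D)-Z_W$ *pieces*. The pieces, over all good $W$, are the components of an induced subgraph of $G$, so there are at most $n/t$ of them. As before, the sets $Z_W$ and the pieces of order less than $x_0$ together contain at most $3\varepsilon n$ vertices. All other pieces are expanders.

**Claim.** *For every $x\ge x_0$, the family $\mathcal F$ of pieces with order in $[x,2x)$ covers at most $nx^{-0.00025}$ vertices.*

Summing the Claim over $x=2^ix_0$ shows that the remaining pieces contain $O(\varepsilon^{5/4})n\le\varepsilon n$ vertices. Then $D$ misses at most $9\varepsilon n\le t^{-1/6000}n$ vertices, which proves the theorem.

*Proof of the Claim.* Suppose it fails. Let $S$ be any vertex set meeting all paths from $\bigcup\mathcal F$ to $D$. We first prove that
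$$|S|\ge nx^{-0.89}.\tag{2}$$

*Case 1: at least half of $\bigcup\mathcal F$ lies in members $W$ with $|W|>x^{1.05}$.*

Fix a good $W$ with $|W|>x^{1.05}$, and put $s=|S\cap W|$. Let $A$ be the union of the components of $W-S$ that avoid $D$. Put $\Lambda=\sum_Xh(X\cap A)$, where $X$ runs over all pieces in $W$.

Compare $Z_W$ with
$$Z'=(Z_W\setminus A)\cup\big((S\cap W)\setminus V(D)\big).$$
We have $|Z'|\le|Z_W|-|Z_W\cap A|+s$. Each set $X\setminus(A\cup S)$ is a union of components of $W-V(D)-Z'$, and
$$h(X)\le h(X\setminus(A\cup S))+h(X\cap A)+4\sigma|X\cap S|.$$
So the $\frac12$-optimality of $Z_W$ gives
$$|Z_W\cap A|\le\tfrac12\Lambda+(2\sigma+1)s.$$
On the other hand, apply Lemma 5(b) to the first decomposition, with the separator $(S\cap W)\cup(Z_W\cap A)$. This gives
$$\Lambda\le h(W)+s+|Z_W\cap A|.$$
Hence $\Lambda\le2h(W)+(4\sigma+4)s$. Every member of $\mathcal F$ inside $W$ lies in $A\cup S$, so
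$$\sum_{X\in\mathcal F,\ X\subseteq W}h(X)\le\Lambda+4\sigma s\le2h(W)+9\sigma s.$$
Here $h(X)\ge\frac12\varepsilon|X|x^{-0.01}$ and $h(W)\le2\varepsilon|W|x^{-0.0105}$. Summing over these $W$ gives
$$9\sigma|S|\ge\varepsilon nx^{-0.01}\left(\tfrac14x^{-0.00025}-4x^{-0.0005}\right),$$
which implies (2).

*Case 2: at least half of $\bigcup\mathcal F$ lies in members $W$ with $|W|\le x^{1.05}$.*

At least $\frac12nx^{-1.05025}$ such members contain a piece of $\mathcal F$, and they are all good. Fix one such $W$, containing $X\in\mathcal F$. Put $s=|S\cap W|$, and let $q$ be the number of paths of $\mathcal Q_W$ that meet $S$. We show that $s+q\ge x^{0.17}$.

Otherwise, at least $a_W/2-q\ge x^{0.2}/8$ paths of $\mathcal Q_W$ end on $D$ and avoid $S$. Their first vertices form a set of at least $x^{0.2}/(8\kappa)$ vertices of $W$. No component of $W-S$ meets both this set and $X\setminus S$, and $|X\setminus S|\ge x/2$. So some union $U$ of components of $W-S$ satisfies
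$$x^{0.2}/(8\kappa)\le|U|\le|W|/2.$$
Now (E2) gives $s\ge x^{0.179}/(8\kappa)\ge x^{0.17}$, a contradiction.

Each vertex lies on at most $\kappa$ listed paths. Summing over these $W$ therefore gives $(\kappa+1)|S|\ge\frac12nx^{-0.88025}$, and (2) follows again.

By (2) and Menger's theorem, there are at least $nx^{-0.89}$ disjoint paths from $\bigcup\mathcal F$ to $D$, with no internal vertex in either set. Since $|\mathcal F|\le n/x$, the pieces containing fewer than $x^{0.1}$ ends account for at most $nx^{-0.9}$ paths. Group the other pieces dyadically by their number of ends. There are $O(\log x)$ groups, so one group accounts for $N\ge nx^{-0.9}$ paths.

Apply Lemma 9 to this group. For some $j\ge1$, it gives a cycle whose weight exceeds $w(D)$ by at least
$$j\left(x^{0.97}-\frac{24\,w(D)}N\right)\ge j\left(x^{0.97}-\frac{48\,x^{0.9}}\varepsilon\right)>0.$$
This contradicts the choice of $D$. The Claim and Theorem 1 follow. ∎

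## 8. Smaller toughness

*Proof of Proposition 2.* Segal and Verstraete [16, Proposition 7.1] prove the following for $t>14$. If a $t$-tough graph has $q\ge1$ disjoint cycles, each of length at least $14t/(t-14)$ and of total length $M$, then its circumference is at least $Mq^{-86/95}$.

This is at least $M^{9/95}$. So it suffices to show that, for each fixed $\ell\ge3$, disjoint cycles of length at least $\ell$ cover $\Omega(n)$ vertices. For $\ell=3$, use the fact that 2-tough graphs have 2-factors [7].

For the step from $\ell$ to $\ell+1$ we adapt [16, Lemma 4.2]. We may assume that there are $q=\Omega(n)$ disjoint cycles of length exactly $\ell$. Delete the vertex set $U$ of a maximal family of disjoint cycles longer than $\ell$.

Suppose a component contains two of the $q$ cycles intact. Three disjoint paths between them would give a cycle of length at least $4\ell/3$, by averaging over the three pairs of paths. This would contradict maximality. So we can delete at most two vertices separating the two cycles, which increases the number of components. Repeat while possible.

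If we end with $P$ components, we have deleted at most $|U|+2P$ vertices. Hence $q\le|U|+3P$, while toughness gives $P\le\max\{1,|U|/(t-2)\}$. Thus $|U|=\Omega(n)$. ∎

*Proof of Proposition 3.* Let $H_0$ be a single vertex, serving as both of its two *poles*. Form $H_r$ from two disjoint copies of $H_{r-1}$ and two new poles $a,b$, by joining $a$ to the first pole and $b$ to the second pole of each copy. Then $H_r$ has maximum degree at most three. Let $G_r$ be the line graph of $H_r$ together with two universal vertices. It has $n=2^{r+2}-2$ vertices.

*Toughness.* For $F\subseteq E(H_r)$, let $c$ be the number of components of $H_r-F$ that contain an edge but no pole. Put $\psi=2|F|-3c$. We claim that

* $\psi\ge0$ always;
* $\psi\ge2$ if $F$ separates the poles;
* $\psi\ge3$ if $F$ separates the poles and some pole is not isolated.

This is clear for $r=0$. For $r\ge1$, the value $\psi$ is the sum of the contributions of two *branches*, each consisting of a copy of $H_{r-1}$ and its two attaching edges. By induction, a branch contributes at least the following amount.

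| attaching edges in $F$ | 0 | 1 | 2 |
|---|---|---|---|
| poles of the copy connected within it | 0 | 2 | 1 |
| poles of the copy separated within it | 2 | 2 | 1 |

So a branch that does not connect $a$ to $b$ contributes at least 1, and at least 2 if it retains an attaching edge. The claim follows.

Consequently, if $H_r-F$ has $c'$ components containing an edge, then $2|F|\ge3c'-3$. A disconnecting set of $G_r$ consists of both universal vertices and such a set $F$. It leaves $c'$ components and has size $|F|+2\ge3c'/2$. So $G_r$ is $3/2$-tough.

*Circumference.* Every path between the poles of $H_i$ has $2i$ edges. Let $P$ be a path in $H_r$. For each $i$, at most two of the nested copies of $H_i$ contain an end of $P$. So there are at most $4r$ maximal copies containing no end of $P$, and they cover all but $O(r)$ vertices. Only two edges leave such a copy, so $P$ either avoids it or crosses it once from pole to pole. Hence $|P|=O(r^2)$.

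Now let $e_1,\dots,e_m$ be a path in the line graph. Since $H_r$ has maximum degree at most three, each vertex occurs at most twice in the sequence $e_i\cap e_{i+1}$, and then consecutively. Removing repetitions gives a path in $H_r$, so $m=O(r^2)$. The vertices of any cycle of $G_r$ are covered by two such paths and the two universal vertices. Therefore $\operatorname{circ}(G_r)=O(\log^2n)$. ∎
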